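\documentclass[12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]

\newcommand{\R}{\mathbb R}
\newcommand{\cH}{\mathcal H}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cU}{\mathcal U}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cP}{\mathcal P}
\newcommand{\HS}{\mathfrak S^2}
\newcommand{\eps}{\varepsilon}
\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\title[One dimensional Hartree-Fock at positive density]{Modified scattering for the one dimensional Hartree-Fock equation at positive density}
\author{Claude}
\date{Autonomous unpublished manuscript}

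\begin{document}

\begin{abstract}
We prove that smooth homogeneous equilibria of the Hartree-Fock and Hartree equations on the line are asymptotically stable under small localised perturbations, provided that their dispersion relation is uniformly convex and that they satisfy a Penrose condition. Even without exchange term, such results were restricted to dimensions two and higher. The density of the perturbation decays at the sharp rate $1/t$, and the perturbation scatters after a logarithmic phase correction, which we compute. Near the vacuum this correction vanishes for the Hartree-Fock equation, by a cancellation due to Mal\'ez\'e. We show that, for localised integrable interactions with nonzero mean, every nonzero stable equilibrium destroys the cancellation: small perturbations in generic directions do not scatter to linear waves.
\end{abstract}

\maketitle

\section{Introduction}

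\subsection{The Hartree-Fock equation and its homogeneous equilibria}

This paper is about the large time behaviour of an infinitely extended Fermi gas on the line, governed by
\begin{equation}\label{HF}
i\partial_t\gamma=[-\partial_x^2+W_\gamma,\gamma],\qquad W_\gamma=w_1*\rho_\gamma-\mathcal X_\gamma .
\end{equation}
The unknown $\gamma$ is a self-adjoint operator on $L^2(\R)$, its density is $\rho_\gamma(x)=\gamma(x,x)$, and the exchange operator $\mathcal X_\gamma$ has kernel $w_2(x-y)\gamma(x,y)$. As in \cite{NY}, we allow two potentials. The Hartree-Fock equation is the case $w_1=w_2$, the Hartree equation is the case $w_2=0$, and $w_1=\pm\delta_0$, $w_2=0$ gives the cubic Schr\"odinger equation for density matrices. We refer to \cite{BPS} for the derivation of \eqref{HF}, and to \cite{CDSM} for its formulation as an equation for a random field with covariance $\gamma$.

Let $D=-i\partial_x$. Every Fourier multiplier $g(D)$ with $0\le g\in L^1\cap L^\infty$ is a stationary solution. It describes a homogeneous gas with momentum distribution $g$. Throughout the paper $w_1,w_2$ are real even measures, and
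\begin{equation}\label{standing}
\int\jb x\,d|w_1|+\int\jb x^{14}\,d|w_2|<\infty,\qquad 0\le g\in\mathcal S(\R).
\end{equation}
If $\gamma=g(D)+Q$, equation \eqref{HF} becomes
\begin{equation}\label{eqQ}
i\partial_tQ=[\theta(D),Q]+[W_Q,g(D)]+[W_Q,Q],\qquad \theta(p)=p^2-\frac1{2\pi}(\hat w_2*g)(p).
\end{equation}
We ask whether the gas returns to equilibrium after a small localised disturbance, and how the disturbance escapes to infinity.

\subsection{Stability of equilibria and long range scattering}

For the Hartree equation these questions go back to Lewin and Sabin, who solved the Cauchy problem in \cite{LS1} and proved scattering in dimension $d=2$ in \cite{LS2}. Higher dimensions and rougher potentials were treated by Chen, Hong and Pavlovi\'c \cite{CHP}, Collot and de Suzzoni \cite{CS1,CS2}, Hadama \cite{H}, and Borie, Hadama and Sabin \cite{BHS}. Pointwise decay of the density for $d\ge3$ is due to You \cite{Y} and Smith \cite{S}. With a perturbative exchange term, asymptotic stability was proved by Collot, Danesi, de Suzzoni and Mal\'ez\'e \cite{CDSM} for $d\ge4$, and by Nguyen and You \cite{NY} for $d\ge3$. These results are quantum counterparts of Landau damping \cite{MV,BMM,HNR,HNX}. In all of them the perturbation scatters to a linear wave.

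On the line, the Hartree equation with a contact interaction is also known as the Alber equation of ocean wave theory, and its linearisation was shown to be damped in \cite{AAPS}. We know of no nonlinear asymptotic stability result for \eqref{HF} with $d=1$ and $g\neq0$. This dimension is critical, because the mean field $W_Q$ decays like $t^{-d}$, which is no longer integrable.

Near the vacuum $g=0$, the effect of such a decay is well understood. Small solutions of the cubic Schr\"odinger equation on the line scatter after a logarithmic correction of their phase \cite{O,HN,KP,IT}. Long range effects also occur for the Hartree-Fock equation with Coulomb interaction in dimensions $d\geq2$ \cite{W,KLYY}. In contrast, Mal\'ez\'e \cite{M} discovered that for $d=1$, $g=0$ and a finite measure $w_1=w_2$, the direct and exchange terms cancel at leading order, so that small localised solutions scatter with no correction. That paper is our starting point. We prove asymptotic stability at positive density, and we determine what becomes of this cancellation.

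\subsection{Linear response and loss of the cancellation}\label{subsec:response}

For $k\in\R$ set
\[
v_k(p)=\int_{-1/2}^{1/2}\theta'(p+sk)\,ds,\qquad h_k(p)=\int_{-1/2}^{1/2}g'(p+sk)\,ds .
\]
Let $\mu=\delta_0+|w_2|$ and $\cH=L^2(\R,\mu)$. Define $J:L^1(\R)\to\cH$ and $B_k:\cH\to L^\infty(\R)$ by
\[
Jf(z)=\frac1{2\pi}\int e^{ipz}f(p)\,dp,\qquad B_kr(p)=\hat w_1(k)r(0)-\int e^{-ipz}r(z)\,dw_2(z).
\]
All these objects are even in $k$, and $B_kJ$ has the real kernel $\frac1{2\pi}(\hat w_1(k)-\hat w_2(p-q))$. The response of the gas to a wave with wave number $k$ and phase velocity $\zeta$ is described by the dielectric operator on $\cH$,
\begin{equation}\label{defD}
\cD(k,\zeta)=1+J\,\frac{h_k}{\zeta-v_k}\,B_k,\qquad \im\zeta>0 .
\end{equation}

\begin{definition}
The equilibrium $g$ is \emph{stable} if $\inf\theta''>0$ and if $\cD(k,\zeta)$ is invertible, with
\begin{equation}\label{penrose}
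\sup_{k\in\R,\ \im\zeta>0}\|\cD(k,\zeta)^{-1}\|_{\cH\to\cH}<\infty .
\end{equation}
\end{definition}

If $w_2=0$, then $\theta''=2$, $\cH=\mathbb C$, and \eqref{penrose} is the usual quantum Penrose condition. In general $\cD-1$ is compact, and a nontrivial kernel at some $k>0$, $\im\zeta>0$ gives an exponentially growing mode of the linearised equation. Examples of stable equilibria are given in Proposition \ref{prop:examples}.

For a stable equilibrium, $\cD^{-1}$ extends continuously to real $\zeta$ (see the proof of Lemma \ref{lem:hom}). With $e_q(z)=e^{iqz}$, we define
\begin{equation}\label{defGamma}
\Gamma(p,q)=\big(B_0\,\cD(0,\theta'(p))^{-1}e_q\big)(p).
\end{equation}
This is a forward scattering amplitude in the sense of Landau's theory of Fermi liquids \cite{L}. In the vacuum $\Gamma(p,q)=\hat w_1(0)-\hat w_2(p-q)$, and the cancellation of \cite{M} is the identity $\Gamma(p,p)=0$: two fermionic waves travelling at the same speed do not interact. Inside a gas they still interact through the polarisation of the background. We will see that this restores the long range effect.

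\subsection{Main results}

We write $\HS$ for the Hilbert-Schmidt class, and $H^{4,6}$ for the real Banach space of self-adjoint operators such that
\[
\|Q\|_{H^{4,6}}:=\|\jb{(x,y)}^6Q(x,y)\|_{H^4(\R^2)}<\infty .
\]
The transform $\widehat Q(k,p)$ is defined in Subsection \ref{subsec:notations}. The function $\widehat Q(0,\cdot)$ is the momentum distribution of $Q$.

\begin{theorem}\label{th:main}
Assume \eqref{standing} and let $g$ be stable. There exist $\eps_0,C>0$ with the following property. If $\eps:=\|Q_0\|_{H^{4,6}}\le\eps_0$, then \eqref{eqQ} has a unique global solution with $Q(0)=Q_0$ and $\jb DQ\jb D\in C(\R,\HS)$, and
\begin{equation}\label{decay}
\|\partial_x^j\rho_{Q(t)}\|_{L^\infty}\le C\eps\jb t^{-1-j},\qquad j=0,1,2 .
\end{equation}
There are $Q_\infty\in\HS$ and real continuous functions $\Phi,\rho_\infty$ vanishing at infinity such that, for $t\ge1$ and $\Theta(t)=t\,\theta(D)+(\log t)\,\Phi(D)$,
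\begin{align}
\big\|Q(t)-e^{-i\Theta(t)}Q_\infty e^{i\Theta(t)}\big\|_{\HS}&\le C\eps\,t^{-1/4},\label{modscat}\\
\sup_{u\in\R}\big|t\,\rho_{Q(t)}(tu)-\rho_\infty(u)\big|&\le C\eps\,t^{-1/4}.\label{selfsim}
\end{align}
Finally, $\widehat Q(t,0,\cdot)$ has a limit $f_\infty$ in $\jb p^{-2}H^1(\R)$ as $t\to\infty$, and
\begin{equation}\label{phase}
\Phi(p)=-\frac1\pi\im\int\frac{\Gamma(p,q)f_\infty(q)}{\theta'(p)-\theta'(q)+i0}\,dq .
\end{equation}
\end{theorem}

For $g=0$, formula \eqref{phase} reads $\Phi=\frac12(\hat w_1(0)-\hat w_2(0))f_\infty$. This is the familiar correction for the cubic Schr\"odinger equation, and it is zero for the Hartree-Fock equation, in agreement with \cite{M}. Our second theorem shows that the vacuum is exceptional.

\begin{theorem}\label{th:nolinear}
In the setting of Theorem \ref{th:main}, assume one of the following:
\begin{enumerate}
\item[(a)] $w_1=w_2=w\in L^1(\R)$, $\int w\neq0$ and $g\not\equiv0$;
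\item[(b)] $\hat w_1(0)\neq\hat w_2(0)$.
\end{enumerate}
Then there is an open dense set $\mathcal O\subset H^{4,6}$ such that, for every $Q_*\in\mathcal O$ and every sufficiently small $\eps>0$, the solution with $Q_0=\eps Q_*$ has $\Phi\not\equiv0$, and $e^{it\theta(D)}Q(t)e^{-it\theta(D)}$ has no limit in $\HS$ as $t\to\infty$.
\end{theorem}

Apart from stability, the theorems put no restriction on the size of $g$, $w_1$ or $w_2$. They apply in particular to the one dimensional analogues of the equilibria of \cite{CDSM} and of \cite{NY}.

\begin{proposition}\label{prop:examples}
Under \eqref{standing}, $g$ is stable in each of the following cases:
\begin{enumerate}
\item[(i)] $\|g'\|_{W^{2,1}}$ is small enough, depending on $w_1$ and $w_2$;
\item[(ii)] $g$ is even, $g'<0$ on $(0,\infty)$, $\hat w_1\ge0$, and $\int\jb x^{14}d|w_2|$ is small enough, depending on $g$ and $w_1$.
\end{enumerate}
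\end{proposition}

\begin{remark}
Case (i) contains $g(p)=T^{-1/2}g_*(T^{-1/2}p)$ for any $0\le g_*\in\mathcal S$ and large $T$. It therefore covers the Hartree-Fock gas at high temperature, at any density and for interactions of any size and sign. Case (ii) covers the defocusing Hartree and cubic Schr\"odinger equations around the Fermi-Dirac distribution at every positive temperature.
\end{remark}

\begin{remark}
The rate $1/t$ is sharp: we show that $\rho_\infty\not\equiv0$ whenever $\int\rho_{Q_0}\ne0$. We have not optimised the assumptions of regularity and decay, and for $g=0$ those of \cite{M} are weaker. The Fermi sea at zero temperature is not covered.
\end{remark}

\begin{remark}
The constraint $0\le\gamma\le1$ plays no role in the proofs. If $0<g<1$, it holds for $g(D)+\eps Q_*$ when $\widehat Q_*\in C_c^\infty(\R^2)$ and $\eps$ is small, hence for a dense set of directions in $\mathcal O$.
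\end{remark}

\begin{remark}
Conjugating the kernel of $\gamma$ reverses time, changes $g(p)$ into $g(-p)$, and changes $\cD(k,\zeta)$ into the complex conjugate of $\cD(k,-\bar\zeta)$. Stability is preserved, so we only consider $t\ge0$.
\end{remark}

Let us describe the proof. As in \cite{HN,KP}, we combine a slowly growing high norm with a uniform bound on a modified profile. The weighted norms used near the vacuum are not suitable here, because the response of the gas creates a jump across the diagonal in the momentum kernel of the profile. We measure instead the regularity along the diagonal, uniformly in the distance $k$ to it. Following \cite{MV,BMM}, we treat the linearised equation as a Volterra equation and estimate the mean field in $L^\infty_kL^2_t$. In that norm, regularity of the profile and decay of the field in $kt$ are exchanged without loss.

The main difficulty is the term in which all derivatives fall on the mean field. It must be estimated without losing even a logarithm, although for non-quadratic $\theta$ its resonances depend on the momentum, as pointed out in \cite{NY}. Lemma \ref{lem:key} avoids any analysis of these resonances by writing this term as a convolution with an oscillating kernel. To sum over frequencies, we use a Besov norm in which the time integral is taken first, in the manner of \cite{CL}.

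\subsection{Notations}\label{subsec:notations}

We write $\jb x=(1+|x|^2)^{1/2}$ and $\hat w(k)=\int e^{-ikx}dw(x)$. The space $C^n$ carries the sum of the sup norms of the derivatives of order at most $n$. Implicit constants depend only on $g,w_1,w_2$. We fix $\delta=1/100$. For an operator $Q$ we set
\[
\widehat Q(k,p)=\frac1{2\pi}\iint e^{-ikx-ipz}Q\big(x+\tfrac z2,x-\tfrac z2\big)\,dx\,dz,\qquad \xi=p+\tfrac k2,\quad \xi'=p-\tfrac k2 .
\]
This is the kernel of $Q$ in momentum space at $(\xi,\xi')$. Thus $\|Q\|_{\HS}=\|\widehat Q\|_{L^2}$, and $Q$ is self-adjoint if and only if $\widehat Q$ is \emph{symmetric}, meaning that $\widehat Q(-k,p)=\overline{\widehat Q(k,p)}$. We abbreviate $F(k,\cdot)$ to $F(k)$.

For functions of $p$ we write $f^a=f(\cdot+a)$ and $\Delta_af=f^a-f$. With the weight $\omega(k,p)=\jb k^2\jb\xi\jb{\xi'}$, and for $\Lambda\ge1$, we define
\begin{gather*}
\|f\|_{Y^n_k}=\sum_{j\le n}\|\omega(k,\cdot)\partial_p^jf\|_{L^2},\qquad \|F\|_{X^n}=\sup_k\|F(k)\|_{Y^n_k},\\
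\|f\|_{k,\Lambda}=\|f\|_{Y^4_k}+\Lambda^{3/4}\sup_{|a|\le1/\Lambda}\|\Delta_af\|_{Y^4_k}.
\end{gather*}
We have $|\partial_p\omega|\lesssim\omega$, and $\omega$ changes by a bounded factor under bounded translations of $(k,p)$. In particular $\|f\|_{k,\Lambda}\lesssim\|f\|_{Y^5_k}$. The letter $\lambda$ ranges over $1,2,4,\dots$, and $\chi_\lambda(t,k)$ is the indicator function of $\{\lambda\le\jb{kt}<2\lambda\}$.

\subsection{Organization of the paper}

Section \ref{sec:local} introduces the profile, the local solution and the bootstrap estimate, which is proved in Section \ref{sec:boot}. Theorems \ref{th:main} and \ref{th:nolinear} are proved in Sections \ref{sec:main} and \ref{sec:nolinear}. The appendices contain the local theory and the proof of Proposition \ref{prop:examples}. Except in Appendix \ref{app:examples}, $g$ is assumed stable.

\section{Local solution of \eqref{eqQ}}\label{sec:local}

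The product of operators corresponds, for their transforms, to
\begin{equation}\label{product}
\begin{aligned}
(U\#F)(k,p)&=\int U\big(\ell,\xi-\tfrac\ell2\big)F\big(k-\ell,p-\tfrac\ell2\big)\,d\ell,\\
(F\#U)(k,p)&=\int U\big(\ell,\xi'+\tfrac\ell2\big)F\big(k-\ell,p+\tfrac\ell2\big)\,d\ell .
\end{aligned}
\end{equation}
The derivative $\partial_p$ obeys the Leibniz rule for $\#$, and
\begin{equation}\label{leibniz}
\Delta_a(U\#F)=U^a\#\Delta_aF+(\Delta_aU)\#F,\qquad \partial_k(U\#F)=U\#\partial_kF+\tfrac12(\partial_pU)\#F .
\end{equation}
By Fourier inversion, $Q(x+\frac z2,x-\frac z2)=\int e^{ikx}(J\widehat Q(k))(z)\,dk$, and therefore $\widehat{W_Q}(k)=B_kJ\widehat Q(k)$. Moreover $\theta(\xi)-\theta(\xi')=kv_k$ and $g(\xi)-g(\xi')=kh_k$. We introduce
\[
F(t,k)=e^{itkv_k}\widehat Q(t,k),\qquad r(t,k)=Je^{-itkv_k}F(t,k),\qquad V(t,k)=e^{itkv_k}B_kr(t,k).
\]
Here $F$ and $V$ are the profiles of $Q$ and $W_Q$. Both are symmetric, and
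\begin{equation}\label{density}
\rho_{Q(t)}(x)=\int e^{ikx}\,r(t,k)(0)\,dk .
\end{equation}
With $M_k(\tau)=h_ke^{i\tau v_k}B_kJe^{-i\tau v_k}$, equation \eqref{eqQ} is equivalent to
\begin{equation}\label{eqF}
\partial_tF=L(t,k)F+N,\qquad L(t,k)=ikM_k(kt),\qquad N=-i(V\#F-F\#V).
\end{equation}

Let $\cZ$ be the completion of the symmetric functions in $C_c^\infty(\R^2)$ for the norm $\|F\|_{X^5}+\|\partial_kF\|_{X^1}$. Since $\omega\lesssim\jb{(k,p)}^4$, the Sobolev inequality in $k$ shows that $Q_0\mapsto\widehat Q_0$ is bounded from $H^{4,6}$ to $\cZ$. The following is proved in Appendix \ref{app:local}.

\begin{theorem}\label{th:local}
For $Q_0\in H^{4,6}$, equation \eqref{eqF} has a maximal solution $F\in C^1([0,T^*),\cZ)$ with $F(0)=\widehat Q_0$. If $T^*<\infty$, then $\|F(t)\|_{X^2}$ is unbounded. The corresponding solution of \eqref{eqQ} is the only one such that $\jb DQ\jb D$ is continuous in $\HS$. If $\eps=\|Q_0\|_{H^{4,6}}$ is small, then $T^*>1$, and $\|F(t)\|_{\cZ}\lesssim\eps$, $\|N(t)\|_\cZ\lesssim\eps^2$ for $0\le t\le1$.
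\end{theorem}

For $t\ge1$ we isolate the long range part of $N$ by setting
\begin{equation}\label{defR}
\phi(t,p)=\int V(t,\ell,p)\,d\ell,\qquad R=N+i\big(\phi(t,\xi)-\phi(t,\xi')\big)F .
\end{equation}
The function $\phi$ is real because $V$ is symmetric. Let $m(t,k)=\min(1,|k|+\jb t^{-1})$. For $1\le T<T^*$ we define
\begin{equation}\label{defE}
\begin{aligned}
\cE(T)={}&\sup_{k,\ \Lambda\ge1,\ 0\le t\le T}\ \jb t^{-\delta}\int_0^t\Big(\|N(s,k)\|_{k,\Lambda}+m(s,k)\|\partial_kN(s,k)\|_{Y^1_k}\Big)ds\\
&+\sup_{k,\ 1\le t\le T}\ t^{1-\delta}\int_t^T\Big(\|R(s,k)\|_{Y^1_k}+\jb{ks}^{-1}\|N(s,k)\|_{Y^0_k}\Big)ds .
\end{aligned}
\end{equation}
On compact time intervals the integrands are bounded uniformly in $k$ and $\Lambda$ (see Appendix \ref{app:local}). Hence $\cE$ is finite and continuous, and $\cE(1)\lesssim\eps^2$. Our main estimate is the following.

\begin{proposition}\label{prop:boot}
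There exist $E_0,C_1>0$, independent of $T$, such that if $E:=\eps+\cE(T)\le E_0$, then $\cE(T)\le C_1E^2$.
\end{proposition}

We end this section with the basic estimates. From $\jb k+\jb p\lesssim\jb\xi+\jb{\xi'}$ we get
\begin{equation}\label{w1}
\|\omega^{-1}\|_{L^2_p\cap L^\infty_p}\lesssim\jb k^{-3},\qquad\|\jb p\,\omega^{-1}\|_{L^2_p}\lesssim\jb k^{-2}.
\end{equation}
From $\jb k^2\lesssim\jb\ell^2+\jb{k-\ell}^2$ and $\jb x\lesssim\jb\ell\jb{x\pm\ell}$ we get
\begin{equation}\label{w2}
\omega(k,p)\lesssim\big(\jb\ell^{-2}+\jb{k-\ell}^{-2}\big)\jb\ell^3\,\omega\big(k-\ell,p\pm\tfrac\ell2\big).
\end{equation}
By Minkowski's inequality, it follows that
\begin{equation}\label{prodest}
\|(U\#F)(k)\|_{Y^0_k}\lesssim\|F\|_{X^0}\int\big(\jb\ell^{-2}+\jb{k-\ell}^{-2}\big)\jb\ell^3\|U(\ell)\|_{L^\infty}\,d\ell,
\end{equation}
and likewise for $F\#U$. Using the definition of $h_k$ for $|k|\le1$, and $kh_k=g(\xi)-g(\xi')$ for $|k|\ge1$, we have for each $j$
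\begin{equation}\label{hk}
\|\omega\,\partial_p^jh_k\|_{L^2\cap L^\infty}\lesssim\jb k^2,\qquad\|\jb ph_k\|_{Y^j_k}+\|\partial_k(kh_k)\|_{Y^j_k}\lesssim\jb k^3 .
\end{equation}

\begin{lemma}\label{lem:free}
Let $0\le n\le7$. Uniformly in $k$, $\tau$ and the interval $I$,
\begin{align}
\|e^{i\tau v_k}B_kr\|_{C^n}&\lesssim\jb\tau^n\|r\|_\cH,\label{fa}\\
\jb\tau^n\|Je^{-i\tau v_k}f\|_\cH&\lesssim\|f\|_{W^{n,1}}\lesssim\jb k^{-3}\|f\|_{Y^n_k},\label{fb}\\
\|\jb\tau^nJe^{-i\tau v_k}f\|_{L^2_\tau(\R,\cH)}&\lesssim\|f\|_{H^n}\lesssim\jb k^{-3}\|f\|_{Y^n_k},\label{fc}\\
\Big\|\int_Ie^{i\tau v_k}B_kr(\tau)\,d\tau\Big\|_{H^n}&\lesssim\|\jb\tau^nr\|_{L^2(I,\cH)} .\label{fd}
\end{align}
\end{lemma}

\begin{proof}
We have $v_k'\ge\inf\theta''>0$, and $v_k-2p$ is bounded with all its derivatives, uniformly in $k$. Thus composition with $v_k$ or $v_k^{-1}$ is uniformly bounded on $W^{n,1}$ and $H^n$. By \eqref{standing}, $\jb z^n\in\cH$, so that $\int\jb z^n|r|\,d\mu\lesssim\|r\|_\cH$. This gives \eqref{fa}.

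For fixed $z$, the function $\tau\mapsto2\pi(Je^{-i\tau v_k}f)(z)$ is the Fourier transform of $(e^{ipz}f/v_k')\circ v_k^{-1}$. The norm of the latter in $W^{n,1}$ or $H^n$ is at most $C\jb z^n$ times that of $f$. Taking the norm in $\cH$ and using \eqref{w1}, we obtain \eqref{fb} and \eqref{fc}. Finally, by Plancherel's theorem,
\[
\Big\|e^{-ipz}\int_Ie^{i\tau v_k(p)}r(\tau)(z)\,d\tau\Big\|_{H^n_p}\lesssim\jb z^n\|\jb\tau^nr(\tau)(z)\|_{L^2_\tau(I)} .
\]
We integrate against $\mu$ and apply the Cauchy-Schwarz inequality to get \eqref{fd}.
\end{proof}

\begin{lemma}\label{lem:L}
For $0\le n\le5$,
\[
\|M_k(\tau)f\|_{Y^n_k}\lesssim\jb k^{-1}\|f\|_{Y^n_k},\qquad\|(\partial_kL(t,k))f\|_{Y^1_k}\lesssim\jb{kt}^{-2}\|f\|_{Y^4_k}.
\]
\end{lemma}

\begin{proof}
The first bound follows from \eqref{hk}, \eqref{fa} and \eqref{fb}. For the second, let $\|f\|_{Y^4_k}=1$ and write $Lf=i(kh_k)e^{itkv_k}B_kJe^{-itkv_k}f$. By \eqref{fa} and \eqref{fb},
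\[
\|e^{itkv_k}B_kJe^{-itkv_k}f\|_{C^1}\lesssim\jb k^{-3}\jb{kt}^{-3}.
\]
The same holds with $\partial_kB_k$ in place of $B_k$, since $\hat w_1'$ is bounded. By \eqref{hk}, the terms in which $\partial_k$ falls on $kh_k$ or on $B_k$ are $O(\jb{kt}^{-3})$ in $Y^1_k$.

The function $\partial_k(kv_k)-2p$ is bounded with all its derivatives. So the term coming from the left exponential is $O(|kt|\jb{kt}^{-3})$, by the bound on $\jb ph_k$. The term coming from the right exponential has the same size, because $\|\partial_k(kv_k)f\|_{W^{4,1}}\lesssim\jb k^{-2}$ by \eqref{w1}, while $\|kh_k\|_{Y^1_k}\lesssim|k|\jb k^2$.
\end{proof}

We will measure the mean field by $A(t,k)=\jb k^3\|r(t,k)\|_\cH$. By Lemma \ref{lem:free},
\begin{equation}\label{VA}
\|V(t,k)\|_{C^n}\lesssim\jb k^{-3}\jb{kt}^nA(t,k),\qquad A(t,k)\lesssim\jb{kt}^{-n}\|F(t,k)\|_{Y^n_k}.
\end{equation}

\section{Proof of Proposition \ref{prop:boot}}\label{sec:boot}

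\subsection{The linearised flow}

For $k\in\R$, let $\cU_k(\tau,\tau_0)$ be the propagator of $\partial_\tau f=iM_k(\tau)f$. By Lemma \ref{lem:L}, it is well defined on $Y^n_k$ for $n\le 5$ and grows at most exponentially. The propagator of $\partial_tf=L(t,k)f$ is $\cU_k(kt,ks)$.

\begin{lemma}\label{lem:hom}
Let $0\le n\le5$, $\tau_0\ge0$, and $r(\tau)=Je^{-i\tau v_k}\cU_k(\tau,\tau_0)f$ for $\tau\ge\tau_0$. Then
\begin{align}
\|\jb\tau^nr\|_{L^2([\tau_0,\infty),\cH)}&\lesssim\jb k^{-3}\|f\|_{Y^n_k},\label{h1}\\
\sup_{\tau\ge\tau_0}\|\cU_k(\tau,\tau_0)f-f\|_{Y^n_k}&\lesssim\jb k^{-1}\|f\|_{Y^n_k},\label{h2}
\end{align}
and $\cU_k(\tau,\tau_0)f$ converges in $Y^n_k$ as $\tau\to\infty$. The same statements hold for $\tau\le\tau_0\le0$.
\end{lemma}

\begin{proof}
We have
\begin{equation}\label{duh}
\cU_k(\tau,\tau_0)f=f+ih_k\int_{\tau_0}^\tau e^{i\sigma v_k}B_kr(\sigma)\,d\sigma .
\end{equation}
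Extend $r$ by zero to $\tau<\tau_0$. Then $r=r^0+K_k*r$, where
\[
r^0(\tau)=\mathbf 1_{\tau\ge\tau_0}Je^{-i\tau v_k}f,\qquad K_k(\tau)=i\mathbf 1_{\tau\ge0}\,Je^{-i\tau v_k}h_kB_k .
\]
By \eqref{fa}, \eqref{fb} and \eqref{hk}, $\|K_k(\tau)\|_{\cH\to\cH}\lesssim\jb\tau^{-7}$. Write $\widetilde u(\zeta)=\int_0^\infty e^{i\zeta\tau}u(\tau)\,d\tau$. Then $1-\widetilde K_k(\zeta)=\cD(k,\zeta)$. Hence $\cD$ and its first five derivatives in $\zeta$ are bounded and continuous on $\{\im\zeta\ge0\}$, with bounds uniform in $k$. By \eqref{penrose} the same is true of $\cD^{-1}$. For large $\im\zeta$,
\begin{equation}\label{laplace}
\widetilde r(\zeta)=\cD(k,\zeta)^{-1}\,\widetilde{r^0}(\zeta).
\end{equation}
The right side belongs to the $\cH$-valued Hardy space of the upper half plane. By the Paley-Wiener theorem and the injectivity of the Laplace transform, $r\in L^2$ and \eqref{laplace} holds down to the real axis. Multiplication by $\cD(k,\cdot)^{-1}$ is bounded on $H^n(\R,\cH)$. So $\|\jb\tau^nr\|_{L^2}\lesssim\|\jb\tau^nr^0\|_{L^2}$, and \eqref{h1} follows from \eqref{fc}.

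We now apply \eqref{fd} and the $L^\infty$ bound in \eqref{hk} to \eqref{duh}. This gives \eqref{h2}, and also the convergence by the Cauchy criterion. Since $B_kJ$ is real, $\overline{M_k(\tau)f}=M_k(-\tau)\bar f$. Since $\mu$ is even, $\|J\bar f\|_\cH=\|Jf\|_\cH$. The case of negative $\tau$ follows by conjugation.
\end{proof}

\begin{lemma}\label{lem:inhom}
Fix $k\in\R$, let $\partial_tf=L(t,k)f+S$, and set $A_f(t)=\jb k^3\|Je^{-itkv_k}f(t)\|_\cH$. If $\|\cdot\|$ is one of the norms $\|\cdot\|_{Y^n_k}$ with $n\le5$, or $\|\cdot\|_{k,\Lambda}$, then for $0\le t_0\le t$
\begin{equation}\label{i1}
\|f(t)\|\lesssim\|f(t_0)\|+\int_{t_0}^t\|S(s)\|\,ds .
\end{equation}
Moreover
\begin{equation}\label{i2}
A_f(t)\lesssim\jb{kt}^{-4}\|f(0)\|_{Y^4_k}+\int_0^t\min\big(\jb{kt}^{-4}\|S(s)\|_{Y^4_k},\ \|S(s)\|_{Y^0_k}\big)\,ds
\end{equation}
and
\begin{multline}\label{i3}
|k|^{1/2}\|\chi_\lambda A_f\|_{L^2([0,t])}\lesssim\lambda^{-19/4}\|f(0)\|_{k,\lambda}\\
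+\int_0^t\mathbf 1_{\jb{ks}<2\lambda}\min\big(\lambda^{-19/4}\|S(s)\|_{k,\lambda},\ \|S(s)\|_{Y^0_k}\big)\,ds .
\end{multline}
The constants are independent of $k$, $\Lambda$ and $\lambda$.
\end{lemma}

\begin{proof}
Let $\eta\in C_c^\infty(-1,1)$ have integral one. Split a function $u$ as $u_0+u_1$, with $u_1=\Lambda\eta(\Lambda\,\cdot)*u$. Since $\int\eta'=0$,
\begin{equation}\label{split}
\|u_0\|_{Y^4_k}+\Lambda^{-1}\|u_1\|_{Y^5_k}\lesssim\Lambda^{-3/4}\|u\|_{k,\Lambda}.
\end{equation}
For $0\le s\le t$, the operator $\cU=\cU_k(kt,ks)$ is uniformly bounded on each $Y^n_k$ by \eqref{h2}. For $|a|\le1/\Lambda$ we deduce $\|\Delta_a\cU u\|_{Y^4_k}\lesssim\|u_0\|_{Y^4_k}+\Lambda^{-1}\|u_1\|_{Y^5_k}$. So $\cU$ is also uniformly bounded for $\|\cdot\|_{k,\Lambda}$. Duhamel's formula gives \eqref{i1}. Together with \eqref{fb} for $n=4$ and $n=0$, it gives \eqref{i2}.

For \eqref{i3} we may assume $k\ne0$. Consider the homogeneous solution equal to $u$ at time $s$. Its contribution to the left side vanishes unless $\jb{ks}<2\lambda$. By \eqref{h1} and the substitution $\tau=kt$, this contribution is $O(\lambda^{-n}\|u\|_{Y^n_k})$ for $n=0,4,5$. By \eqref{split} with $\Lambda=\lambda$, it is also $O(\lambda^{-19/4}\|u\|_{k,\lambda})$. We conclude by Duhamel's formula and Minkowski's inequality.
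\end{proof}

\subsection{Estimates on the profile and on the mean field}

In the rest of this section $E=\eps+\cE(T)\le E_0\le1$. We set
\[
\beta(t)=\int\jb{\ell t}^4A(t,\ell)\,d\ell .
\]

\begin{lemma}\label{lem:bounds}
For $0\le t\le T$ and all $k,\Lambda,\lambda$,
\begin{align}
\|F(t,k)\|_{k,\Lambda}+m(t,k)\|\partial_kF(t,k)\|_{Y^1_k}&\lesssim E\jb t^\delta,\label{b1}\\
|k|^{1/2}\|(\chi_\lambda A)(\cdot,k)\|_{L^2([0,t])}&\lesssim E\lambda^{-19/4}\min(\jb t,\lambda^6)^\delta,\label{b2}\\
A(t,k)&\lesssim E\jb{kt}^{-7/2}.\label{b3}
\end{align}
For $t_0\ge1$ and $I=[t_0,2t_0]\cap[0,T]$,
\begin{equation}\label{b4}
\int_I\beta(t)\,dt\lesssim E .
\end{equation}
\end{lemma}

\begin{proof}
The bound on $F$ in \eqref{b1} is \eqref{i1}. The function $\partial_kF$ solves the linearised equation with source $(\partial_kL)F+\partial_kN$. Since $m$ is nonincreasing in time, \eqref{i1} and Lemma \ref{lem:L} give
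\[
m(t,k)\|\partial_kF(t,k)\|_{Y^1_k}\lesssim E\jb t^\delta+E\int_0^t\big(|k|+\jb s^{-1}\big)\jb{ks}^{-2}\jb s^\delta\,ds\lesssim E\jb t^\delta .
\]

For \eqref{b2} we apply \eqref{i3} with $S=N$. When $s\le\lambda^6$ we use the first entry of the minimum and the first line of \eqref{defE}, which gives the stated bound. When $s\ge\lambda^6$ we use the second entry and the second line of \eqref{defE}. As $\jb{ks}<2\lambda$, this part is $O(E\lambda\cdot\lambda^{-6+6\delta})=O(E\lambda^{-19/4})$. In the same way, splitting \eqref{i2} at $s=\jb{kt}^6$ gives $A\lesssim E\jb{kt}^{-4+6\delta}$, which implies \eqref{b3}.

Finally, by the Cauchy-Schwarz inequality in time and \eqref{b2},
\[
\int_I\beta\,dt\lesssim E\sum_\lambda\lambda^{4-19/4+6\delta}\int_{|\ell|\le2\lambda/t_0}t_0^{1/2}|\ell|^{-1/2}\,d\ell\lesssim E\sum_\lambda\lambda^{-1/4+6\delta}\lesssim E .\qedhere
\]
\end{proof}

For $t\ge1$ we define the modified profile $G$ by
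\[
\Psi(t,p)=\int_1^t\phi(s,p)\,ds,\qquad\psi(t,k,p)=\Psi(t,\xi)-\Psi(t,\xi'),\qquad G=e^{i\psi}F .
\]

\begin{lemma}\label{lem:G}
For $1\le t\le t'\le T$ we have $\|\Psi(t)\|_{C^2}\lesssim E\log t$, $\|G(t)\|_{X^1}\lesssim E$, and
\begin{equation}\label{Gcauchy}
\|G(t',k)-G(t,k)\|_{Y^1_k}\lesssim E\big(\jb{kt}^{-3/2}+t^{-1/2}\big).
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{VA} and \eqref{b3}, $\|\phi(t)\|_{C^2}\lesssim E/t$. This gives the bound on $\Psi$, and $|\partial_p\psi|\lesssim\min(1,|k|)\log t$. By \eqref{eqF} and \eqref{defR},
\[
\partial_tG=e^{i\psi}(ikh_kV+R).
\]
We use $|\partial_p\psi|\lesssim|kt|$ for the first term and $|\partial_p\psi|\lesssim\log t$ for the second. With \eqref{hk}, \eqref{VA} and \eqref{b3}, this gives
\[
\|\partial_tG(t,k)\|_{Y^1_k}\lesssim E|k|\jb{kt}^{-5/2}+(1+\log t)\|R(t,k)\|_{Y^1_k}.
\]
We integrate, using \eqref{defE} on dyadic intervals for the last term, and obtain \eqref{Gcauchy}. The bound on $G$ follows because $G(1)=F(1)$.
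\end{proof}

The next lemma improves on \eqref{prodest}. It replaces the $L^1$ norm of $\chi_\lambda A$ by $t^{-1/2}$ times its $L^2$ norm, which saves the factor $\lambda^{1/2}$ lost in the Cauchy-Schwarz inequality.

\begin{lemma}\label{lem:key}
If $E_0$ is small enough, then for $1\le t\le T$, $j\le5$ and $|a|\le1$,
\[
\big\|(\chi_\lambda\partial_p^jV^a)\#F\big\|_{X^0}\lesssim E\lambda^jt^{-1/2}\|(\chi_\lambda A)(t,\cdot)\|_{L^2}.
\]
\end{lemma}

\begin{proof}
Let $\varphi$ be a real $C^2$ function with $\varphi''\gtrsim t$, and let $b(\ell,\xi)$ have bounded support in $\ell$. We claim that
\begin{equation}\label{osc}
\Big\|\int e^{-i\varphi(\xi-\ell)}b(\ell,\xi)\,d\ell\Big\|_{L^2_\xi}\lesssim t^{-1/2}\|b\|_{L^2_\ell H^1_\xi}.
\end{equation}
By van der Corput's second derivative test \cite[Chapter VIII]{St}, the Fourier transform of $\mathbf 1_{[-n,n]}e^{-i\varphi}$ is $O(t^{-1/2})$, uniformly in $n$. Plancherel's theorem and Fatou's lemma then give $\|e^{-i\varphi}*u\|_{L^2}\lesssim t^{-1/2}\|u\|_{L^2}$ for compactly supported $u$. Write $b(\ell,\xi)=\int e^{i\xi y}b_y(\ell)\,dy$. The left side of \eqref{osc} is at most
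\[
\int\|e^{-i\varphi}*b_y\|_{L^2}\,dy\lesssim t^{-1/2}\Big(\int\jb y^2\|b_y\|_{L^2}^2\,dy\Big)^{1/2},
\]
which proves the claim.

Now fix $t$ and $k$. We have $\chi_\lambda\partial_p^jV(\ell)=e^{it\ell v_\ell}U(\ell)$, where
\[
U(\ell)=\chi_\lambda\,(\partial_p+it\ell v_\ell')^jB_\ell r(t,\ell),\qquad\|U(\ell)\|_{C^1}\lesssim\lambda^j\jb\ell^{-3}(\chi_\lambda A)(t,\ell).
\]
In the first formula of \eqref{product} we insert the identities
\begin{gather*}
\ell\,v_\ell\big(\xi+a-\tfrac\ell2\big)=\theta(\xi+a)-\theta(\xi-\ell+a),\\
F\big(k-\ell,p-\tfrac\ell2\big)=e^{-i\Psi(\xi-\ell)+i\Psi(\xi')}\,G\big(k-\ell,p-\tfrac\ell2\big).
\end{gather*}
We find that $\omega\cdot((\chi_\lambda\partial_p^jV^a)\#F)(k,p)$ is $e^{it\theta(\xi+a)+i\Psi(\xi')}$ times the integral in \eqref{osc}, with
\[
\varphi=t\theta(\cdot+a)+\Psi(t),\qquad b(\ell,\xi)=\omega(k,p)\,U\big(\ell,\xi+a-\tfrac\ell2\big)\,G\big(k-\ell,p-\tfrac\ell2\big),
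\]
where $p=\xi-k/2$. By Lemma \ref{lem:G}, $\varphi''\ge t\inf\theta''-CE\log t\gtrsim t$ if $E_0$ is small. By \eqref{w2} and Lemma \ref{lem:G},
\[
\|b(\ell,\cdot)\|_{H^1}\lesssim\jb\ell^3\|U(\ell)\|_{C^1}\|G\|_{X^1}\lesssim E\lambda^j(\chi_\lambda A)(t,\ell).
\]
The result follows from \eqref{osc}.
\end{proof}

\subsection{Estimates on $N$ and $R$}

\begin{proof}[Proof of Proposition \ref{prop:boot}]
By Theorem \ref{th:local}, the times $s\le1$ contribute $O(\eps^2)$ to \eqref{defE}. Let $1\le t_0\le T$ and $I=[t_0,2t_0]\cap[0,T]$. We will show that, uniformly in $k$ and $\Lambda$, the integral over $I$ of the first integrand in \eqref{defE} is $O(E^2t_0^\delta)$, and that of the second is $O(E^2t_0^{\delta-1})$. The proposition then follows by summing geometric series.

Since $(F\#V)(k)=\overline{(V\#F)(-k)}$ and all the norms are even in $k$, we may replace $N$ by $V\#F$ in the first integrand. By \eqref{prodest} and \eqref{VA},
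\begin{equation}\label{easy}
\|(\partial_p^jV^a)\#U\|_{X^0}\lesssim\beta(t)\|U\|_{X^0},\qquad j\le4 .
\end{equation}

\textbf{Estimate of $N$ at top order.} From \eqref{easy} and \eqref{b1} we get, for $|a|\le1/\Lambda$,
\[
\|V\#F\|_{X^4}+\Lambda^{3/4}\|V^a\#\Delta_aF\|_{X^4}\lesssim Et^\delta\beta(t).
\]
By \eqref{leibniz}, it remains to bound $(\Delta_a\partial_p^jV)\#\partial_p^iF$ in $X^0$ for $i+j\le4$. We have
\begin{equation}\label{diffV}
\Delta_a\partial_p^jV=\int_0^a\partial_p^{j+1}V^{a'}\,da'.
\end{equation}
So the terms with $j\le3$ are $O(\Lambda^{-1}Et^\delta\beta)$. The same is true of the part of the term $j=4$, $i=0$ which comes from $\chi_1V$, because $\jb{\ell t}^5\le 2\jb{\ell t}^4$ there. For $\chi_\lambda V$ with $\lambda\ge2$, we apply Lemma \ref{lem:key} either to the two terms of the difference or under the integral in \eqref{diffV}. Altogether,
\begin{multline}\label{top}
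\|(V\#F)(t,k)\|_{k,\Lambda}\lesssim Et^\delta\beta(t)\\
+E\Lambda^{3/4}\sum_{\lambda\ge2}\min\big(1,\tfrac\lambda\Lambda\big)\lambda^4\,t^{-1/2}\|(\chi_\lambda A)(t,\cdot)\|_{L^2}.
\end{multline}
If $\lambda\ge2$, $t\in I$ and $\chi_\lambda(t,\ell)\ne0$, then $\lambda/(4t_0)\le|\ell|\le2\lambda/t_0$. Hence, by the Cauchy-Schwarz inequality and \eqref{b2},
\begin{align*}
\int_It^{-1/2}\|(\chi_\lambda A)(t,\cdot)\|_{L^2}\,dt&\le\|\chi_\lambda A\|_{L^2(I\times\R)}\\
&\lesssim E\lambda^{-19/4}t_0^\delta\Big(\int_{\lambda/(4t_0)}^{2\lambda/t_0}\frac{d\ell}\ell\Big)^{1/2}\lesssim E\lambda^{-19/4}t_0^\delta .
\end{align*}
Since $\sum_\lambda(\Lambda/\lambda)^{3/4}\min(1,\lambda/\Lambda)\lesssim1$, we deduce from \eqref{top} and \eqref{b4} that
\[
\int_I\|N(t,k)\|_{k,\Lambda}\,dt\lesssim E^2t_0^\delta .
\]

\textbf{Estimate of $\partial_kN$.} The weight $m$ is $1$-Lipschitz in $k$ and at least $\jb t^{-1}$. So $m(t,k)\lesssim\jb{\ell t}\,m(t,k-\ell)$ for $t\ge1$. By \eqref{leibniz}, \eqref{prodest}, \eqref{VA} and \eqref{b1},
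\[
\|m\,\partial_k(V\#F)\|_{X^1}\lesssim\beta(t)\big(\|m\,\partial_kF\|_{X^1}+\|F\|_{X^1}\big)\lesssim Et^\delta\beta(t).
\]
By \eqref{b4}, the integral over $I$ is $O(E^2t_0^\delta)$.

\textbf{Estimate of $R$.} We have $iR(k,p)=\int Z_\ell(p)\,d\ell$, where
\begin{align*}
Z_\ell={}&V\big(\ell,\xi-\tfrac\ell2\big)F\big(k-\ell,p-\tfrac\ell2\big)-V\big(\ell,\xi'+\tfrac\ell2\big)F\big(k-\ell,p+\tfrac\ell2\big)\\
&-\big(V(\ell,\xi)-V(\ell,\xi')\big)F(k,p).
\end{align*}
We claim that
\begin{equation}\label{Zl}
\|Z_\ell\|_{Y^1_k}\lesssim Et^\delta\,|\ell|\jb{\ell t}^2A(t,\ell).
\end{equation}
If $|\ell|\ge1$, each of the three terms satisfies this bound, by \eqref{w2}, \eqref{VA} and \eqref{b1}. Let $|\ell|\le1$. Removing the translations by $\mp\ell/2$ in the first two terms costs $O(|\ell|\,\|V(\ell)\|_{C^2}\|F\|_{X^2})$, which is acceptable. We are left with
\[
\big(V(\ell,\xi)-V(\ell,\xi')\big)\big(F(k-\ell,p)-F(k,p)\big).
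\]
The $C^1$ norm of the first factor is $O(\min(1,|k|)\|V(\ell)\|_{C^2})$. Moreover
\[
\min(1,|k|)\,\|F(k-\ell)-F(k)\|_{Y^1_k}\lesssim Et^\delta|\ell| .
\]
This is immediate from \eqref{b1} if $|k|\le2|\ell|$. Otherwise $\min(1,|k|)\le2m(t,k')$ for all $k'$ between $k-\ell$ and $k$, and we use the bound on $\partial_kF$ in \eqref{b1}. This proves \eqref{Zl}. Since $|\ell|\le\jb{\ell t}/t$, we obtain
\[
\|R(t,k)\|_{Y^1_k}\lesssim Et^{\delta-1}\beta(t).
\]

\textbf{Estimate of $N$ at low frequency.} We have $|\phi(t,\xi)-\phi(t,\xi')|\lesssim|k|\beta(t)$. By \eqref{defR} and the previous step,
\[
\|N(t,k)\|_{Y^0_k}\lesssim Et^\delta\big(|k|+t^{-1}\big)\beta(t)\lesssim\jb{kt}\,Et^{\delta-1}\beta(t).
\]
By \eqref{b4}, the integral over $I$ of the second integrand in \eqref{defE} is thus $O(E^2t_0^{\delta-1})$.
\end{proof}

\section{Proof of Theorem \ref{th:main}}\label{sec:main}

We first close the bootstrap, and then identify the limit of the rescaled mean field.

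\begin{proposition}\label{prop:global}
If $\eps$ is small enough, then $T^*=\infty$ and $\cE(T)\lesssim\eps^2$ for all $T\ge1$. In particular, Lemmas \ref{lem:bounds} and \ref{lem:G} hold for all times, with $\eps$ in place of $E$.
\end{proposition}

\begin{proof}
We may assume $\eps>0$. For small $\eps$ we have $\cE(1)\le\eps$, and Proposition \ref{prop:boot} shows that $\cE(T)\le\eps$ implies $\cE(T)\le4C_1\eps^2\le\eps/2$. By continuity, $\cE(T)\le4C_1\eps^2$ for all $T<T^*$. Then \eqref{b1} and Theorem \ref{th:local} give $T^*=\infty$.
\end{proof}

At $k=0$ we have $\partial_tF=N$, and $N=R$ for $t\ge1$. By \eqref{defE}, $F(t,0)=\widehat Q(t,0)$ converges to a real function $f_\infty$, and
\begin{equation}\label{finfty}
\|F(t,0)-f_\infty\|_{Y^1_0}\lesssim\eps^2\jb t^{\delta-1},\qquad t\ge0 .
\end{equation}
For real $f\in Y^1_0$ we define
\begin{equation}\label{defP}
r_f(\tau)=Je^{-i\tau\theta'}\cU_0(\tau,0)f,\qquad \cP f(p)=\int_\R e^{i\tau\theta'(p)}\big(B_0r_f(\tau)\big)(p)\,d\tau .
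\end{equation}

\begin{lemma}\label{lem:P}
The function $\cP f$ is real, continuous and vanishes at infinity. Moreover $\|\cP f\|_{L^\infty}\lesssim\|f\|_{Y^1_0}$, and
\begin{equation}\label{formulaP}
\cP f(p)=-\frac1\pi\im\int\frac{\Gamma(p,q)f(q)}{\theta'(p)-\theta'(q)+i0}\,dq .
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{h1} with $n=1$, $\|r_f\|_{L^1(\R,\cH)}\lesssim\|f\|_{Y^1_0}$. This gives the bound and the continuity, and the decay follows from the Riemann-Lebesgue lemma. Since $f$ and $B_0J$ are real, $B_0r_f(-\tau)=\overline{B_0r_f(\tau)}$. Thus $\cP f(p)=2\re\big(B_0\widetilde{r_f}(\theta'(p))\big)(p)$. By \eqref{laplace},
\[
\widetilde{r_f}(\zeta)=\frac i{2\pi}\,\cD(0,\zeta)^{-1}\int\frac{f(q)\,e_q}{\zeta-\theta'(q)}\,dq,\qquad\im\zeta>0 .
\]
Letting $\zeta$ tend to $\theta'(p)$ gives \eqref{formulaP}.
\end{proof}

We write $r_\infty$ for $r_{f_\infty}$.

\begin{lemma}\label{lem:limit}
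For $t\ge1$ and $|\tau|\le t^{1/4}$,
\[
\|r(t,\tau/t)-r_\infty(\tau)\|_\cH\lesssim\eps\jb\tau t^{\delta-1/2}.
\]
Moreover $\|r_\infty(\tau)\|_\cH\lesssim\eps\jb\tau^{-7/2}$ for all $\tau\in\R$.
\end{lemma}

\begin{proof}
Let $k=\tau/t$. As $|k|\le1$, the norms of $Y^0_k$ and $Y^0_0$ are equivalent, and we denote the latter by $\|\cdot\|$. We have
\begin{equation}\label{lipk}
\|v_k-v_0\|_{L^\infty}+\|h_k-h_0\|+\|B_k-B_0\|_{\cH\to L^\infty}\lesssim|k| .
\end{equation}
Therefore $\|(M_k(\sigma)-M_0(\sigma))u\|\lesssim|k|\jb\sigma\|u\|$. The difference $d(s)=F(s,k)-\cU_0(ks,0)f_\infty$ solves
\[
\partial_sd=L(s,k)d+N(s,k)+ik\big(M_k(ks)-M_0(ks)\big)\cU_0(ks,0)f_\infty .
\]
Let $t_1=t^{1/2}$. By \eqref{b1}, \eqref{finfty} and Lemmas \ref{lem:L} and \ref{lem:hom},
\begin{align*}
\|d(t_1)\|&\le\|F(t_1,k)-F(t_1,0)\|+\|F(t_1,0)-f_\infty\|+\|f_\infty-\cU_0(kt_1,0)f_\infty\|\\
&\lesssim\eps\big(|k|t_1^{1+\delta}+t_1^{\delta-1}+|k|t_1\big)\lesssim\eps\jb\tau t^{\delta-1/2}.
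\end{align*}
On $[t_1,t]$, the integral of $\|N\|$ is $O(\eps\jb\tau t_1^{\delta-1})$ by \eqref{defE}. The integral of the norm of the other source term is $O(\eps k^2t\jb\tau)=O(\eps\jb\tau t^{-1/2})$. By \eqref{i1}, $\|d(t)\|\lesssim\eps\jb\tau t^{\delta-1/2}$.

We now apply $Je^{-i\tau v_k}$ to $d(t)$. Replacing $v_k$ by $v_0=\theta'$ in this operator costs $O(\eps|\tau k|)=O(\eps t^{-1/2})$, which proves the first assertion. The second follows from \eqref{b3} by letting $t\to\infty$ with $\tau$ fixed.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
Existence and uniqueness follow from Theorem \ref{th:local} and Proposition \ref{prop:global}. Evaluation at $z=0$ is bounded on $\cH$, so \eqref{density} and \eqref{b3} give
\[
\|\partial_x^j\rho_{Q(t)}\|_{L^\infty}\lesssim\eps\int|k|^j\jb k^{-3}\jb{kt}^{-7/2}\,dk .
\]
This proves \eqref{decay} for $t\ge1$, and also for $t\le1$ when $j\le1$. The remaining case $j=2$, $t\le1$ belongs to the local theory, and is treated at the end of Appendix \ref{app:local}.

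We define $\Phi=\cP f_\infty$, so that \eqref{phase} holds, and $\rho_\infty(u)=\int e^{i\tau u}r_\infty(\tau)(0)\,d\tau$. By a change of variables,
\[
t\phi(t)=\int e^{i\tau v_{\tau/t}}B_{\tau/t}\,r(t,\tau/t)\,d\tau,\qquad t\rho_{Q(t)}(tu)=\int e^{i\tau u}r(t,\tau/t)(0)\,d\tau .
\]
We compare these integrals with those defining $\Phi$ and $\rho_\infty$. In all four, the region $|\tau|\ge t^{1/10}$ contributes $O(\eps t^{-1/4})$, by \eqref{b3} and Lemma \ref{lem:limit}. On $|\tau|\le t^{1/10}$, Lemma \ref{lem:limit} and \eqref{lipk} bound the differences by $C\eps t^{1/5+\delta-1/2}\le C\eps t^{-1/4}$. This proves \eqref{selfsim}, and
\[
\|t\phi(t)-\Phi\|_{L^\infty}\lesssim\eps t^{-1/4}.
\]
Consequently there is a bounded real function $\Psi_\infty$ such that
\begin{equation}\label{Psiinf}
\|\Psi(t)-(\log t)\Phi-\Psi_\infty\|_{L^\infty}\lesssim\eps t^{-1/4}.
\end{equation}

By \eqref{Gcauchy} and \eqref{w1}, for $t'\geq t$,
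\[
\|G(t')-G(t)\|_{L^2(\R^2)}^2\lesssim\eps^2\int\jb k^{-6}\big(\jb{kt}^{-3}+t^{-1}\big)\,dk\lesssim\eps^2t^{-1}.
\]
So there is $G_\infty\in L^2(\R^2)$ with
\begin{equation}\label{Ginf}
\|G_\infty\|_{L^2}\lesssim\eps,\qquad\|G(t)-G_\infty\|_{L^2}\lesssim\eps t^{-1/2}.
\end{equation}
Define $\widehat Q_\infty=e^{-i(\Psi_\infty(\xi)-\Psi_\infty(\xi'))}G_\infty$. Since $\widehat Q(t)=e^{-it(\theta(\xi)-\theta(\xi'))}e^{-i\psi(t)}G(t)$, the estimates \eqref{Psiinf} and \eqref{Ginf} give \eqref{modscat}.
\end{proof}

\begin{remark}
By \eqref{product}, $\int N(t,0,p)\,dp=0$. Hence $2\pi r_\infty(0)(0)=\int f_\infty=\int\rho_{Q_0}$. As $r_\infty$ is continuous, $\rho_\infty\not\equiv0$ when this number is not zero.
\end{remark}

\section{Proof of Theorem \ref{th:nolinear}}\label{sec:nolinear}

The main point is that the amplitude \eqref{defGamma} cannot vanish on the whole diagonal. We see this from its behaviour at large momenta, which can be computed for an equilibrium of any size.

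\begin{lemma}\label{lem:Gamma}
Under (a) or (b), there is $p_0\in\R$ such that $\Gamma(p_0,p_0)\ne0$.
\end{lemma}

\begin{proof}
Write $v=\theta'$ and $u=v(p)=2p+O(1)$, and let $p\to+\infty$. In \eqref{defD} with $k=0$ we use
\[
\frac1{\zeta-v}=\frac1\zeta+\frac v{\zeta^2}+\frac{v^2}{\zeta^3}+\frac{v^3}{\zeta^3(\zeta-v)} .
\]
The operators $J\frac{v^3g'}{\zeta-v}B_0=-i\int_0^\infty e^{i\zeta\tau}Je^{-i\tau v}v^3g'B_0\,d\tau$ are uniformly bounded on $\cH$, by \eqref{fa} and \eqref{fb}. With $T_1=Jg'B_0$ and $T_2=Jvg'B_0$, we obtain
\[
\cD(0,u)^{-1}=1-u^{-1}T_1+u^{-2}(T_1^2-T_2)+O(u^{-3}).
\]
Let $b=\hat w_1(0)-\hat w_2$. This is a bounded, real and even function, and $B_0e_q=b(\cdot-q)$. We find
\begin{equation}\label{expansion}
\Gamma(p,p)=b(0)-\frac{(b^2*g)'(p)}{2\pi u}+\frac{c(p)}{u^2}+O(u^{-3}),
\end{equation}
where
\begin{align*}
c(p)={}&\frac1{(2\pi)^2}\iint b(p-q)g'(q)\,b(q-q')\,g'(q')b(q'-p)\,dq\,dq'\\
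&-\frac1{2\pi}\int b(p-q)^2v(q)g'(q)\,dq .
\end{align*}
In case (b) we have $b(0)\ne0$, and the lemma follows.

In case (a) we have $b(0)=0$, and $b$ tends to $\hat w(0)\ne0$ at infinity. By the definition of $\theta$, $\frac1{2\pi}(b*g')(q)=v(q)-2q$. So, by dominated convergence,
\[
\lim_{p\to\infty}c(p)=\frac{\hat w(0)^2}{2\pi}\int g'(q)\big(v(q)-2q-v(q)\big)\,dq=\frac{\hat w(0)^2}\pi\int g=:c_\infty>0 .
\]
If $\Gamma(p,p)$ vanished for all large $p$, then \eqref{expansion} would give $(b^2*g)'(p)\sim\pi c_\infty/p$. This is impossible, because $b^2*g$ is bounded.
\end{proof}

For $Q\in H^{4,6}$ and $k\ne0$, let $(\Omega Q)(k)=\lim_{t\to\infty}\cU_k(kt,0)\widehat Q(k)$. By Lemma \ref{lem:hom}, \eqref{w1} and dominated convergence, the limit also holds in $L^2(\R^2)$, and $\Omega:H^{4,6}\to L^2(\R^2)$ is bounded. With $\Phi_Q=\cP(\widehat Q(0))$, we define a continuous quadratic map from $H^{4,6}$ to $L^2(\R^2)$ by
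\[
\mathcal B(Q)=\big(\Phi_Q(\xi)-\Phi_Q(\xi')\big)\,\Omega Q .
\]

\begin{lemma}\label{lem:B}
Under (a) or (b), the set $\mathcal O=\{Q:\mathcal B(Q)\neq0\}$ is open and dense in $H^{4,6}$.
\end{lemma}

\begin{proof}
The set is open. As $\mathcal B$ is polynomial on every line, $\mathcal O$ is dense as soon as it is not empty.

Let $p_0$ be as in Lemma \ref{lem:Gamma}. Suppose that $\cP f(p_0)=0$ for all real $f\in C_c^\infty(\R)$. Taking $f$ supported away from $p_0$ in \eqref{formulaP}, we see that the smooth function $\Gamma(p_0,\cdot)$ is real. Then the Plemelj formula gives $\cP f(p_0)=\Gamma(p_0,p_0)f(p_0)/\theta''(p_0)$, a contradiction. So there are a real $f\in C_c^\infty(\R)$, a bounded open interval $I$ and $\kappa>0$ such that $|\cP f|\ge\kappa$ on $I$.

By Lemma \ref{lem:P} and \eqref{h2}, there is $k_0\ge1$ such that, for all $k\ge k_0$, $\xi\in I$ and $Q\in H^{4,6}$,
\[
|\cP f(\xi-k)|\le\frac\kappa2,\qquad\|(\Omega Q)(k)-\widehat Q(k)\|_{Y^0_k}\le\frac12\|\widehat Q(k)\|_{Y^0_k}.
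\]
Choose a symmetric $\widehat Q\in C_c^\infty(\R^2)$ with $\widehat Q(0)=f$, whose restriction to $\{k>k_0\}$ is nonzero and supported in $\{\xi\in I\}$. If $k>k_0$ and $\widehat Q(k)\ne0$, the second inequality shows that $(\Omega Q)(k)$ does not vanish almost everywhere on $\{\xi\in I\}$. On that set $|\Phi_Q(\xi)-\Phi_Q(\xi')|\ge\kappa/2$. Hence $\mathcal B(Q)\ne0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:nolinear}]
Fix $Q_*\in\mathcal O$ and let $Q_0=\eps Q_*$. Constants may now depend on $Q_*$. By \eqref{finfty} at $t=0$ and Lemma \ref{lem:P}, $\eps^{-1}\Phi\to\Phi_{Q_*}$ uniformly as $\eps\to0$. By \eqref{i1} and Proposition \ref{prop:global},
\[
\big\|F(t,k)-\eps\,\cU_k(kt,0)\widehat Q_*(k)\big\|_{L^2(\R^2)}\lesssim\eps^2\jb t^\delta .
\]
We have $|G(t)|=|F(t)|$ and $|G_\infty|=|\widehat Q_\infty|$. Taking $t=1/\eps$ here and in \eqref{Ginf}, we see that $\eps^{-1}|\widehat Q_\infty|\to|\Omega Q_*|$ in $L^2$. Let $\sigma=\Phi(\xi)-\Phi(\xi')$. Then
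\[
\lim_{\eps\to0}\eps^{-2}\|\sigma\,\widehat Q_\infty\|_{L^2}=\|\mathcal B(Q_*)\|_{L^2}>0 .
\]
So $\sigma\widehat Q_\infty\ne0$ for all small $\eps$, and in particular $\Phi\not\equiv0$.

If $e^{it\theta(D)}Q(t)e^{-it\theta(D)}$ converged in $\HS$, then $e^{-i\sigma\log t}\widehat Q_\infty$ would converge in $L^2$, by \eqref{modscat}. Comparing the times $t$ and $e^st$, we would get $(e^{-is\sigma}-1)\widehat Q_\infty=0$ for every $s$. Differentiating at $s=0$ would give $\sigma\widehat Q_\infty=0$, a contradiction.
\end{proof}

\appendix

\section{Proof of Theorem \ref{th:local}}\label{app:local}

\textbf{Existence.} By \eqref{VA}, $\|V(t,\ell)\|_{C^j}\lesssim\jb\ell^{-3}\|F\|_{X^j}$ for $j\le5$. In particular $\|\phi\|_{C^1}\lesssim\|F\|_{X^1}$. By \eqref{prodest},
\[
\|(\partial_p^jV)\#U\|_{X^0}\lesssim\|F\|_{X^j}\|U\|_{X^0}.
\]
In the Leibniz expansion of $\partial_p^5(V\#F)$, one of the two factors carries at most two derivatives. Using also \eqref{leibniz} and Lemma \ref{lem:L}, we obtain, uniformly in $t$,
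\begin{equation}\label{tame}
\|LF\|_\cZ\lesssim\|F\|_\cZ,\qquad\|N\|_\cZ\lesssim\|F\|_{X^2}\|F\|_\cZ .
\end{equation}
The bilinear map which defines $N$ is bounded for the norm of $\cZ$ in the same way.

If $F\in C_c^\infty$ is symmetric, then $LF$ and $N$ are symmetric, and they are $C^1$, compactly supported functions of $k$ with values in $\mathcal S(\R)$. So they belong to $\cZ$, and they depend continuously on $t$. By density, the right side of \eqref{eqF} is a continuous map from $\R\times\cZ$ to $\cZ$, which is Lipschitz in $F$ on bounded sets. The Cauchy-Lipschitz theorem gives a maximal solution. The continuation criterion and the bounds on $[0,1]$ follow from \eqref{tame} and Gronwall's lemma.

\textbf{Uniqueness.} For $s=1,2$ let $\|Q\|_s=\|\jb D^sQ\jb D^s\|_{\HS}$. Since $\|Q(t)\|_1\lesssim\|F(t)\|_{X^0}$, our solution is continuous for $\|\cdot\|_1$. The momentum kernel of $W_Q$ is bounded by $C\alpha(\xi-\xi')$, where $\alpha(k)=\|\widehat Q(k)\|_{L^1}$. As $\|\jb\xi^{-s}\jb{\xi'}^{-s}\|_{L^2_p}\lesssim\jb k^{-s}$, we have $\|\jb k^s\alpha\|_{L^2}\lesssim\|Q\|_s$. By Young's inequality, $W_Q$ is bounded on $H^s(\R)$ with norm $O(\|Q\|_s)$. Also $\|\jb\xi^s\jb{\xi'}^s(g(\xi)-g(\xi'))\|_{L^2_p}\lesssim\jb k^s$. Therefore
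\[
\|[W_Q,g(D)]\|_s\lesssim\|Q\|_s,\qquad\|[W_Q,Q']\|_s\lesssim\|Q\|_s\|Q'\|_s .
\]
Uniqueness follows from the case $s=1$, Duhamel's formula and Gronwall's lemma. \qed

\medskip

\textbf{The bound \eqref{decay} for $j=2$ and $t\le1$.} Let $n(t,k)=\|F(t,k)\|_{Y^0_k}$. Since $Q_0\in H^{4,6}$, we have $\|n(0,\cdot)\|_{L^2}\lesssim\eps$. By Lemma \ref{lem:L}, \eqref{w2} and \eqref{VA},
\[
\|\partial_tF(t,k)\|_{Y^0_k}\lesssim n(t,k)+\int\big(\jb\ell^{-2}+\jb{k-\ell}^{-2}\big)\,n(t,\ell)\,n(t,k-\ell)\,d\ell .
\]
By Young's inequality, the linear and bilinear maps in \eqref{eqF} are therefore bounded for the norm $\|\omega F\|_{L^2(\R^2)}$. Solving \eqref{eqF} in this space and using uniqueness, we get $\|n(t,\cdot)\|_{L^2}\lesssim\eps$ on $[0,1]$. Then, by \eqref{density} and \eqref{VA},
\[
\|\partial_x^2\rho_{Q(t)}\|_{L^\infty}\lesssim\int\jb k^{-1}n(t,k)\,dk\lesssim\eps .
\]

\section{Proof of Proposition \ref{prop:examples}}\label{app:examples}

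\textbf{Case (i).} For $1\le j\le4$ we have $\partial_p^j(\theta-p^2)=-\frac1{2\pi}\hat w_2^{(j-1)}*g'$. If $\|g'\|_{L^1}$ is small, then $\theta''\ge1$, and the constants in \eqref{fa} and \eqref{fb} for $n\le2$ depend only on $w_1,w_2$. The kernel $K_k$ of Lemma \ref{lem:hom} then satisfies
\[
\|K_k(\tau)\|\le C\jb\tau^{-2}\|h_k\|_{W^{2,1}}\le C\jb\tau^{-2}\|g'\|_{W^{2,1}},
\]
with $C=C(w_1,w_2)$. So $\|\cD-1\|\le1/2$ when $\|g'\|_{W^{2,1}}$ is small.

\textbf{Case (ii).} We follow the classical argument of Penrose \cite{P}. The function $h_k$ is odd, and negative on $(0,\infty)$. Let
\[
\Pi(k,\zeta)=\frac1{2\pi}\int\frac{h_k(p)}{\zeta-2p}\,dp=\frac1\pi\int\frac{|p\,h_k(p)|}{4p^2-\zeta^2}\,dp=\frac1{2\pi i}\int_0^\infty e^{i\zeta\tau}\,\widehat{h_k}(2\tau)\,d\tau .
\]
Since $|\widehat{h_k}(2\tau)|\lesssim\jb k^{-1}\jb\tau^{-2}$, the last formula shows that $\Pi$ is continuous on $\R\times\{\im\zeta\ge0\}$ and tends to zero at infinity.

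We claim that $\Pi$ never takes a value in $(-\infty,0]$. If $\re\zeta=0$, the second formula gives $\Pi>0$. If $\re\zeta\ne0$ and $\im\zeta>0$, it gives $\im\Pi\ne0$. If $\zeta$ is real and nonzero, then $\im\Pi=-\frac14h_k(\zeta/2)\ne0$. As $\hat w_1$ is continuous, bounded and nonnegative, it follows that $\inf|1+\hat w_1\Pi|>0$. This settles the case $w_2=0$.

Now let $\int\jb x^{14}d|w_2|\to0$. Then $v_k-2p\to0$ uniformly with its derivatives. So $\theta''\geq1$, and the constants in Lemma \ref{lem:free} remain bounded. The exchange part of $B_k$ tends to zero as an operator from $\cH$ to $C^2$. Hence, uniformly in $(k,\zeta)$, $\cD$ differs by $o(1)$ from the operator
\[
r\mapsto r+\hat w_1(k)\,r(0)\,y,\qquad y=-i\int_0^\infty e^{i\zeta\tau}Je^{-i\tau v_k}h_k\,d\tau .
\]
The vector $y$ is bounded in $\cH$. The integrands which define $y(0)$ and $\Pi$ differ by at most $C\min(\tau\|v_k-2p\|_{L^\infty},\jb\tau^{-2})$, so $y(0)=\Pi+o(1)$ uniformly. The above operator thus has the uniformly bounded inverse
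\[
r\mapsto r-\frac{\hat w_1(k)\,r(0)}{1+\hat w_1(k)y(0)}\,y,
\]
and \eqref{penrose} follows by a Neumann series. \qed

\end{document}
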